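\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\CP}{\mathbb{CP}^2}

\begin{document}

\title{Non-closed Hamiltonian orbits of Lagrangian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every symplectic four-manifold contains a closed Lagrangian surface whose Hamiltonian orbit is not closed. The surface is a smooth limit of Hamiltonian images of itself that are not exact in its Weinstein neighborhood. In particular the Lagrangian flux conjecture fails in $\R^4$ and in $\CP$. The proof changes the flux of a surface by carrying small non-orientable summands around its loops.
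\end{abstract}
\maketitle

\section*{Introduction}

Let $L$ be a closed Lagrangian submanifold of a symplectic manifold $(M,\omega)$. The Lagrangians $C^1$-close to $L$ are the graphs of closed one-forms in a Weinstein neighborhood, and the graphs of exact forms are Hamiltonian isotopic to $L$. One would like to know whether the Hamiltonian orbit of $L$ can come back near $L$ in any other way. This leads to two questions.
\begin{itemize}
\item[(A)] Is the Hamiltonian orbit of $L$ closed in the space of Lagrangian submanifolds?
\item[(B)] Does $L$ have a Weinstein neighborhood $N$ such that every Hamiltonian image of $L$ contained in $N$ is exact in $N$?
\end{itemize}
Question (A) was raised by Ono \cite{Ono2}, for the $C^1$ topology, as a relative version of the flux conjecture proved in \cite{Ono1}. A positive answer is known as the \textit{Lagrangian flux conjecture}. Atallah, Chass\'e, Leclercq and Shelukhin \cite{ACLS} study it for the Hausdorff topology. They also ask whether a Hamiltonian image of $L$ in a small neighborhood $N$ must be Hamiltonian isotopic to $L$ inside $N$, and (B) is the weak form of that question. They answer it positively for several classes of rational Lagrangians.

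From dimension six on, both questions have local counterexamples. These come from Chekanov's classification of product tori \cite{Che}, and they exist in every symplectic manifold \cite{ACLS}. In dimension four, the examples we know of are tori in closed non-monotone toric surfaces, arising from work of Brendel and Schmitz \cite{BS} and of Schmitz \cite{Sch}. They depend on the global shape of the moment polygon, and no torus in $\R^4$ behaves in this way (see Section 5). To our knowledge both questions have remained open for $\R^4$, for $\CP$, and for a general symplectic four-manifold. We answer them in all these cases.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be any symplectic four-manifold, and let $k\geq 14$ with $k\equiv 2\pmod 4$. Then $M$ contains a Lagrangian surface $K\cong\#^k\RP$ with the following property. There are a closed non-exact one-form $\beta$ on $K$ and a number $\delta>0$ such that, if $K_s$ denotes the graph of $s\beta$ in a Weinstein neighborhood of $K$, the set
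\[
\{s\in(-\delta,\delta)\mid K_s \text{ is Hamiltonian isotopic to } K\}
\]
is countable and dense in $(-\delta,\delta)$.
\end{theorem}

Thus (A) fails in the $C^\infty$ topology, and hence in the $C^1$ and Hausdorff topologies. Taking $s\neq0$ in the set and letting $s\to0$ shows that (B) fails as well. The examples are abundant: there is a non-empty $C^1$-open set of Lagrangian surfaces in which every surface has this property, provided that two of its periods are rationally independent.

Theorem \ref{thm:main} is one case of a more general flexibility statement. After twelve small cross-caps are added to a Lagrangian surface, the flux of a Lagrangian isotopy no longer prevents it from being approximated by a Hamiltonian one.

\begin{theorem}\label{thm:flex}
Let $\Sigma$ be a closed connected surface and $W\subset T^*\Sigma$ an open disk bundle. There are a Lagrangian surface $K\subset W$, diffeomorphic to $\Sigma\#(\#^{12}\RP)$ and homologous to the zero section modulo $2$, and a dense subgroup $\Gamma\subset H^1(\Sigma;\R)$, such that the following holds. For every isotopy $\Phi_t\colon W\to M$, $t\in[0,1]$, of symplectic embeddings into a symplectic four-manifold, $\Phi_1(K)$ is a $C^\infty$-limit of Hamiltonian images of $\Phi_0(K)$. If the flux of the isotopy lies in $\Gamma$, then $\Phi_1(K)$ is Hamiltonian isotopic to $\Phi_0(K)$.
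\end{theorem}

\begin{remark}
The closed surfaces that embed as Lagrangians in $\R^4$ are the torus and the surfaces $\#^k\RP$ with $k\geq6$ and $k\equiv2\pmod 4$ \cite{Giv,Aud,She,Nem}. Theorem \ref{thm:main} covers all the non-orientable ones except $k=6$ and $k=10$. We do not decide these two cases.
\end{remark}

We fix some conventions. Unless stated otherwise, Lagrangians are closed, connected and embedded. Hamiltonian isotopies are compactly supported, and $L\sim L'$ means that $L$ and $L'$ are Hamiltonian isotopic. Cotangent bundles carry the form $d(p\,dq)$. For an isotopy $\iota_t\colon L\to M$ of Lagrangian embeddings, the one-forms
\[
\sigma_t=\iota_t^*\bigl(\omega(\partial_t\iota_t,\cdot)\bigr)
\]
are closed, and the \textit{flux} of the isotopy is $\int_0^1[\sigma_t]\,dt\in H^1(L;\R)$. Its value on a loop is the area of the cylinder that the loop sweeps out. The flux of an isotopy of symplectic embeddings $W\to M$ is defined by the same formula, and lies in $H^1(W;\R)=H^1(\Sigma;\R)$. We use the Weinstein neighborhood theorem, also in families, and the standard fact that $\iota_0(L)\sim\iota_1(L)$ if every $\sigma_t$ is exact (see \cite{MS}).

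The idea of the proof is the following. Any disk in a Lagrangian surface can be replaced by a small non-orientable piece. Unlike the boundary of a disk, the boundary of such a piece can have a non-zero period, which we call its \textit{charge}. A Hamiltonian isotopy can carry the piece once around a closed curve. When the piece returns, the period of every loop crossing that curve once has changed by the charge. Two pieces with rationally independent charges then produce a dense set of changes.

Several ingredients are classical. The insertion of four cross-caps is a standard use of Polterovich's surgery \cite{Pol}; compare \cite[Section 2.1]{Eva}. The diffeomorphisms obtained by carrying a disk around a loop go back to Birman \cite{Bir}. Incommensurable shifts of periods also underlie Chekanov's examples. What is new here is that in dimension four such shifts can be produced inside an arbitrarily small ball.

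The paper is organized as follows. Section 1 reduces the problem to finding Hamiltonian diffeomorphisms that preserve a Lagrangian and act non-trivially on its homology. Section 2 constructs them. Section 3 turns them into a criterion for Hamiltonian isotopy, and Section 4 deduces the two theorems. Section 5 treats tori and lists what remains open.

\section{Reduction to monodromy}

In this section we show that a Hamiltonian diffeomorphism preserving a Lagrangian identifies some of its non-exact deformations with one another.

Let $L$ be a Lagrangian in a symplectic manifold $W$. Fix a Weinstein neighborhood $N\subset W$, identified with a disk bundle in $T^*L$. Fix also a linear map $a\mapsto\alpha_a$ from $H^1(L;\R)$ to closed one-forms, with $[\alpha_a]=a$. For small $a$ we write
\[
L_a\subset N
\]
for the graph of $\alpha_a$. A path $a(t)$ gives an isotopy $L_{a(t)}$ with $[\sigma_t]=\dot a(t)$. Two graphs in $N$ of cohomologous closed forms are Hamiltonian isotopic, by linear interpolation. In particular, every Lagrangian sufficiently $C^1$-close to $L$ is Hamiltonian isotopic to some $L_a$ with $a$ small.

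\begin{prop}\label{prop:monodromy}
Let $\psi$ be a Hamiltonian diffeomorphism of $W$ with $\psi(L)=L$, and put $g=\psi|_L$. Then for all $a$ in some neighborhood of $0\in H^1(L;\R)$,
\[
L_a\sim L_{(g^{-1})^*a}\quad\text{in } W.
\]
\end{prop}

\begin{proof}
If $a$ is small, all the Lagrangians $\psi(L_{sa})$, $s\in[0,1]$, are $C^1$-close to $\psi(L)=L$. They therefore lie in $N$, and $\psi(L_a)$ is the graph of a closed form $\eta$.

Let $\ell$ be a loop in $L$. Its lifts to the graphs $L_{sa}$ sweep out a cylinder $C$ of area $a(\ell)$. The cylinder $\psi(C)$ lies in $N$ and has the same area. One of its boundary circles is $g(\ell)$, on the zero section. The other lies on the graph of $\eta$ and projects to a loop homotopic to $g(\ell)$. Stokes' theorem for $p\,dq$ gives $a(\ell)=[\eta](g_*\ell)$. Hence $[\eta]=(g^{-1})^*a$, and $L_a\sim\psi(L_a)\sim L_{(g^{-1})^*a}$.
\end{proof}

\section{The pushing moves}

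We now construct surfaces to which Proposition \ref{prop:monodromy} applies with many different $g$. We begin with the local model. Let $D\subset\R^2$ be the closed unit disk.

\begin{lemma}\label{lem:model}
There is a properly embedded Lagrangian surface $P\subset T^*\R^2$ that coincides with the zero section over the complement of the disk of radius $1/2$, and whose part over $D$ is diffeomorphic to $\#^4\RP$ with an open disk removed.
\end{lemma}

\begin{proof}
In $\C^2$ consider the Lagrangian plane and torus
\[
\Pi=\{z_2=\bar z_1+1\},\qquad T=\{|z_1|=|z_2|=1\}.
\]
Their intersection points correspond to the two points at which the circles $|z_1|=1$ and $|z_1+1|=1$ meet. A vector tangent to both $\Pi$ and $T$ has the form $(v,\bar v)$ with $v$ tangent to both circles, so it is zero. Thus $\Pi$ and $T$ meet transversely in two points.

Lagrangian surgery \cite{Pol} replaces the two sheets near each of these points by an embedded Lagrangian annulus. The result is a connected embedded Lagrangian $P$ that agrees with $\Pi$ outside a compact set. Identify $(\C^2,\Pi)$ with $(T^*\R^2,\R^2)$ by an affine symplectic map. After rescaling, the compact set lies over the disk of radius $1/2$. The part of $P$ over $D$ is then compact and connected, has one boundary circle, and has Euler characteristic $1+0-4=-3$.

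It remains to see that this part is non-orientable. Rescale it and insert it in a Lagrangian torus in $\R^4$. This gives a closed Lagrangian surface with $\chi=-4$. A closed orientable Lagrangian surface $S\subset\R^4$ has $\chi(S)=-[S]\cdot[S]=0$, so our surface is non-orientable, and so is the inserted part.
\end{proof}

\begin{defn}\label{def:L}
Let $\Sigma$ be a closed connected surface, and let $D_1,\dots,D_m\subset\Sigma$ be disjoint closed disks, $m\geq2$, each identified with $D$. Over each $D_i$, replace the zero section of $T^*\Sigma$ by the part of $P$ over $D$. Then multiply the cotangent fibers by a number $\varepsilon>0$. We denote the resulting Lagrangian by $L\subset T^*\Sigma$, and its projection by $\pi\colon L\to\Sigma$.

Let $d_i\in H_1(L;\R)$ be the class of $\partial D_i$, with either orientation. The \textit{charges} of a class $a\in H^1(L;\R)$ are the numbers $a(d_1),\dots,a(d_m)$.
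\end{defn}

The surface $L$ is diffeomorphic to $\Sigma\#(\#^{4m}\RP)$. The map $\pi$ has degree one modulo $2$, so $L$ is homologous to the zero section modulo $2$.

\begin{lemma}\label{lem:homology}
The map $\pi^*\colon H^1(\Sigma;\R)\to H^1(L;\R)$ is injective, and all charges of a class in its image vanish. The classes $d_1,\dots,d_{m-1}$ are linearly independent.
\end{lemma}

\begin{proof}
Every loop in $\Sigma$ can be moved off the disks $D_i$, and it then lies in $L$. So $\pi_*$ is surjective on first homology, and $\pi^*$ is injective. The charges of $\pi^*b$ vanish because $\partial D_i$ bounds in $\Sigma$.

Let $Z=\partial D_1\cup\dots\cup\partial D_{m-1}$. Each component of $L$ cut open along $Z$ contains one of the $m$ inserted pieces, so it is non-orientable. Hence $H_2(L,Z;\R)=0$, and $H_1(Z;\R)\to H_1(L;\R)$ is injective.
\end{proof}

Every class in $H^1(\Sigma;\Z)$ is dual to a union of disjoint co-oriented simple closed curves, namely a regular fiber of a map to the circle. We may therefore fix co-oriented simple closed curves $c_1,\dots,c_r$ whose dual classes $e_1,\dots,e_r$ generate $H^1(\Sigma;\Z)$. This does not require $\Sigma$ to be orientable.

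\begin{prop}\label{prop:push}
Let $W\subset T^*\Sigma$ be an open disk bundle. If $\varepsilon$ is small enough, then $L\subset W$, and for all $i$ and $j$ there is a Hamiltonian diffeomorphism $\psi_{ij}$ of $W$ that preserves $L$ and acts on $H_1(L;\R)$ by
\begin{equation}\label{eq:push}
\ell\longmapsto \ell\pm(\pi^*e_j)(\ell)\,d_i .
\end{equation}
The sign depends only on $i$ and $j$.
\end{prop}

\begin{proof}
Fix $i$ and $j$. The curve $c_j$ is two-sided and $\Sigma$ is connected. So after an isotopy, $c_j$ is the core of an embedded annulus
\[
A=[-2,2]\times\R/\Z,
\]
with coordinates $(x,\theta)$, such that $D_i\subset(-1,1)\times\R/\Z$ and $A$ misses the other disks. We take $\partial_x$ to give the co-orientation of $c_j$. Choose a smooth function $\rho(x)$ equal to $1$ on $[-1,1]$ and to $0$ near $\pm2$, and define an isotopy of $\Sigma$, supported in $A$, by
\[
\varphi_t(x,\theta)=(x,\theta+t\rho(x)),\qquad t\in[0,1].
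\]

\textit{Step 1. The Hamiltonian diffeomorphism.} The cotangent lift $\widehat\varphi_t$ is the Hamiltonian flow of $\rho(x)p_\theta$, and it preserves the zero section. The map $\varphi_1$ is the identity on $[-1,1]\times\R/\Z$ and outside $A$. So $\widehat\varphi_1$ is the identity over all the disks $D_1,\dots,D_m$. It follows that $\widehat\varphi_1(L)=L$.

The lifts $\widehat\varphi_t$ commute with multiplication of the fibers by $\varepsilon$. Hence for small $\varepsilon$ the compact set $\bigcup_t\widehat\varphi_t(L)$ lies in $W$. There are finitely many pairs $(i,j)$, so one value of $\varepsilon$ works for all of them. Multiply the Hamiltonian by a function with compact support in $W$ that equals $1$ near this set, and let $\psi_{ij}$ be the time-one map. It agrees with $\widehat\varphi_1$ on $L$.

\textit{Step 2. The action on homology.} Let $c_\pm=\{\pm3/2\}\times\R/\Z$, oriented by $\theta$. Over the two annuli $1\leq|x|\leq2$ the surface $L$ is the zero section. The restriction $g$ of $\psi_{ij}$ to $L$ is a Dehn twist in each of these annuli, and is the identity elsewhere.

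A loop $\ell$ in $L$ crosses each of $c_-$ and $c_+$ algebraically $n=(\pi^*e_j)(\ell)$ times. The function $\rho$ increases by $1$ across the first annulus and decreases by $1$ across the second. Therefore
\[
g_*\ell=\ell+n\bigl([c_-]-[c_+]\bigr).
\]
The curves $c_-$, $c_+$ and $\partial D_i$ bound a pair of pants in $L$, so $[c_-]-[c_+]=\pm d_i$. This proves \eqref{eq:push}.
\end{proof}

\begin{remark}
Take $\Sigma$ to be a Lagrangian torus in $\R^4$ and $m=2$. Then $d_1\neq0$ by Lemma \ref{lem:homology}, so the map \eqref{eq:push} has infinite order when $e_j\neq0$. Thus $\R^4$ contains a Lagrangian $\#^{10}\RP$ whose Hamiltonian monodromy has infinite image in the automorphisms of first homology.
\end{remark}

\section{A criterion for Hamiltonian isotopy}

Fix $W$, and fix $L\subset W$ as in Proposition \ref{prop:push}. Define the deformations $L_a\subset W$ as in Section 1. A single pushing move changes $a$ only slightly, and Proposition \ref{prop:monodromy} applies only while $a$ stays small. In this section we arrange arbitrarily long sequences of moves that respect this restriction.

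Put $V=H^1(\Sigma;\R)$ and choose a norm on it.

\begin{defn}
For $a\in H^1(L;\R)$, let $\Gamma_a\subset V$ be the subgroup generated by the vectors $a(d_i)e_j$, that is,
\[
\Gamma_a=\sum_{i=1}^m a(d_i)\,H^1(\Sigma;\Z).
\]
\end{defn}

If two of the charges of $a$ are rationally independent, then $\Gamma_a$ is dense in $V$.

\begin{prop}\label{prop:criterion}
There are a neighborhood $U$ of $0\in H^1(L;\R)$ and a number $R>0$ such that the following hold for every $a\in U$.
\begin{enumerate}
\item If $b,b'\in V$ have norm less than $R/2$ and $b'-b\in\Gamma_a$, then
\[
L_{a+\pi^*b}\sim L_{a+\pi^*b'}\quad\text{in } W.
\]
\item Suppose that some charge of $a$ is non-zero. Let $\Phi_t\colon W\to M$ be an isotopy of symplectic embeddings into a symplectic four-manifold, with flux $f\in V$. If $\gamma\in\Gamma_a$ and $|\gamma-f|<R/4$, then
\[
\Phi_0(L_a)\sim\Phi_1\bigl(L_{a+\pi^*(\gamma-f)}\bigr)\quad\text{in } M.
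\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_0$ be a neighborhood of $0$ on which Proposition \ref{prop:monodromy} holds for all the maps $\psi_{ij}$. Choose $U$ and $R$ so that, for every $a\in U$, we have $a+\pi^*b\in U_0$ whenever $|b|<R$, and
\begin{equation}\label{eq:small}
S(a):=\sum_{i,j}|a(d_i)|\,|e_j|<R/4 .
\end{equation}

\textit{Step 1. One move.} Let $g$ be the restriction of $\psi_{ij}$ to $L$. Since $(\pi^*e_j)(d_i)=0$, the inverse of the map \eqref{eq:push} is obtained by changing its sign. Hence $(g^{-1})^*$ sends a class $a'$ to $a'\mp a'(d_i)\,\pi^*e_j$. By Lemma \ref{lem:homology}, the class $a+\pi^*b$ has the same charges as $a$. Proposition \ref{prop:monodromy} now gives
\begin{equation}\label{eq:step}
L_{a+\pi^*b}\sim L_{a+\pi^*b'}\qquad\text{if } |b|,|b'|<R \text{ and } b'-b=\pm a(d_i)e_j .
\end{equation}
Both signs are allowed because the relation is symmetric in $b$ and $b'$.

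\textit{Step 2. Proof of (1).} Write $b'-b=\sum n_{ij}\,a(d_i)e_j$ with integers $n_{ij}$, and regard $n=(n_{ij})$ as a point of $\Z^{mr}$. As $\tau$ goes from $0$ to $1$, round each coordinate of $\tau n$ towards zero. When several coordinates jump at the same $\tau$, change them one at a time. This gives a lattice path from $0$ to $n$ with unit steps. Each of its vertices differs from some point $\tau n$ by at most $1$ in every coordinate.

Apply the map $(u_{ij})\mapsto b+\sum u_{ij}\,a(d_i)e_j$ to this path. We obtain a sequence in $V$ from $b$ to $b'$, with steps $\pm a(d_i)e_j$, that stays within distance $S(a)$ of the segment $[b,b']$. By \eqref{eq:small} all its terms have norm less than $R$. So \eqref{eq:step} applies to each step.

\textit{Step 3. Proof of (2).} Some charge is non-zero, so the vectors $a(d_i)e_j$ span $V$. Rounding coefficients shows that every point of $V$ is within distance $S(a)<R/4$ of $\Gamma_a$.

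Let $f(t)$ be the flux of the isotopy over $[0,t]$. Choose $0=t_0<\dots<t_q=1$ such that $|f(t)-f(t_\nu)|<R/4$ for $t\in[t_\nu,t_{\nu+1}]$. Then choose $\gamma_\nu\in\Gamma_a$ with
\[
|\gamma_\nu-f(t_\nu)|<R/4,\qquad \gamma_0=0,\qquad \gamma_q=\gamma .
\]
For $t\in[t_\nu,t_{\nu+1}]$ put $b_\nu(t)=\gamma_\nu-f(t)$, so that $|b_\nu(t)|<R/2$. Consider the Lagrangian isotopy
\[
t\longmapsto\Phi_t\bigl(L_{a+\pi^*b_\nu(t)}\bigr).
\]
The class $[\sigma_t]$ is the sum of two terms. The motion of $\Phi_t$ contributes $\pi^*\dot f(t)$, and the motion inside $W$ contributes $\pi^*\dot b_\nu(t)=-\pi^*\dot f(t)$. So every $\sigma_t$ is exact, and the two ends of this isotopy are Hamiltonian isotopic in $M$.

At time $t_{\nu+1}$, part (1) lets us replace $\gamma_\nu-f(t_{\nu+1})$ by $\gamma_{\nu+1}-f(t_{\nu+1})$. The Hamiltonian isotopy that does this has compact support in $W$, so $\Phi_{t_{\nu+1}}$ carries it into $M$. Concatenating these isotopies joins $\Phi_0(L_a)$ to $\Phi_1(L_{a+\pi^*(\gamma-f)})$.
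\end{proof}

\section{Non-closed orbits}

We can now prove the two theorems. When $m\geq3$, call $a\in U$ \textit{generic} if $a(d_1)$ and $a(d_2)$ are rationally independent. By Lemma \ref{lem:homology}, the classes that are not generic lie in countably many hyperplanes.

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Take $m=3$ and a generic $a\in U$, and put $K=L_a$ and $\Gamma=\Gamma_a$. The group $\Gamma$ is dense. Let $f$ be the flux of $\Phi_t$. If $f\in\Gamma$, apply Proposition \ref{prop:criterion}(2) with $\gamma=f$. In general, apply it to a sequence $\gamma_n\in\Gamma$ converging to $f$. The Hamiltonian images $\Phi_1(L_{a+\pi^*(\gamma_n-f)})$ of $\Phi_0(K)$ then converge smoothly to $\Phi_1(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ be a product torus in a Darboux ball of $M$, and let $W$ be a Weinstein neighborhood of it. Write $k=4m+2$, so that $m\geq3$ and $L\cong\#^k\RP$. Take a generic $a\in U$ and a primitive class $e\in H^1(\Sigma;\Z)$, and put
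\[
K=L_a,\qquad \beta=\alpha_{\pi^*e},\qquad K_s=L_{a+s\pi^*e}.
\]
Translating the fibers of $T^*L$ by $\alpha_a$ gives a Weinstein neighborhood of $K$ in which $K_s$ is the graph of $s\beta$, for $|s|$ small. The form $\beta$ is not exact, by Lemma \ref{lem:homology}. Choose $\delta$ so that these graphs are defined for $|s|<\delta$ and $\delta|e|<R/2$.

If $|s|<\delta$ and $s\in\Z\,a(d_1)+\Z\,a(d_2)$, then $se\in\Gamma_a$, and $K_s\sim K$ by Proposition \ref{prop:criterion}(1). These values of $s$ are dense.

Conversely, suppose that $K_s\sim K$. Choose a loop $\ell$ in $K$ on which $\beta$ has period $1$. The graphs between $K$ and $K_s$ sweep out a cylinder of area $s$, from $\ell$ to a loop $\ell_s\subset K_s$. A Hamiltonian isotopy taking $K_s$ to $K$ moves $\ell_s$ through a cylinder of area zero, because $\oint dH_t=0$ at every time. The union of the two cylinders has boundary on $K$. Hence $s$ belongs to the group $\omega(H_2(M,K;\Z))$, which is countable.
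\end{proof}

The proof also gives the claim of genericity made in the introduction. A Lagrangian sufficiently $C^1$-close to $L$ is Hamiltonian isotopic to some $L_a$ with $a\in U$. It therefore has the property in Theorem \ref{thm:main} whenever the periods $a(d_1)$ and $a(d_2)$ are rationally independent. As for (B), the period of $p\,dq$ on $\ell_s$ is the area $s$ of a thin cylinder. So for small $s\neq0$ the surface $K_s$ is non-exact in any given Weinstein neighborhood of $K$.

Theorem \ref{thm:flex} also has consequences on a large scale.

\begin{corollary}\label{cor:isotopic}
Let $\Sigma_0,\Sigma_1\subset M$ be Lagrangian isotopic surfaces, with neighborhoods $O_0$ and $O_1$. Then there are Hamiltonian isotopic Lagrangians $K_0\subset O_0$ and $K_1\subset O_1$, diffeomorphic to $\Sigma_0\#(\#^{12}\RP)$, such that $K_i$ is homologous to $\Sigma_i$ modulo $2$ inside $O_i$.
\end{corollary}

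\begin{proof}
Extend the Lagrangian isotopy to an isotopy of symplectic embeddings $\Phi_t\colon W\to M$ of a disk bundle, so thin that $\Phi_i(W)\subset O_i$ for $i=0,1$. Take $K_0=\Phi_0(K)$, and let $K_1$ be a Hamiltonian image of $K_0$ sufficiently close to $\Phi_1(K)$.
\end{proof}

For example, the Clifford torus in $\CP$ is Lagrangian isotopic to a torus in any given ball. So every neighborhood of the Clifford torus contains a Lagrangian $\#^{14}\RP$ that is homologous to it modulo $2$ in that neighborhood, and that a Hamiltonian isotopy moves into the given ball.

\begin{remark}
With more disks, any prescribed flux $f=\sum_{j=1}^r f_je_j$ can be realized exactly. Take $m=r+2$. By Lemma \ref{lem:homology} there is a class $a_0$ with $a_0(d_j)=f_j$ for $j\leq r$ and $a_0(d_{r+1})=1$. For large integers $n$, the class $a=a_0/n$ lies in $U$ and $f\in\Gamma_a$. Proposition \ref{prop:criterion}(2) then gives $\Phi_0(L_a)\sim\Phi_1(L_a)$ for every isotopy with flux $f$.
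\end{remark}

\section{Further problems}

In $\R^4$ the use of non-orientable surfaces cannot be avoided, at least for the $C^1$ topology. We include the short argument, which uses only the classical invariants.

\begin{prop}\label{prop:tori}
Let $T_n\subset\R^4$ be pairwise Hamiltonian isotopic Lagrangian tori that converge in $C^1$ to a Lagrangian torus $T$. Then for large $n$, the torus $T_n$ is the graph of an exact form over $T$.
\end{prop}

\begin{proof}
Let $A$ and $\mu$ be the area class and the Maslov class of $T$. For large $n$, the torus $T_n$ is the graph of a closed form $\eta_n$ with $[\eta_n]\to0$. Under the projection to $T$, its area class is $A+[\eta_n]$ and its Maslov class is $\mu$. Since the $T_n$ are Hamiltonian isotopic, the classes $A+[\eta_n]$ lie in one orbit of the stabilizer of $\mu$ in $GL(H_1(T;\Z))$.

The class $\mu$ is non-zero, by a theorem of Viterbo \cite{Vit}. Take a basis of $H_1(T;\Z)$ whose first vector spans the kernel of $\mu$. The stabilizer then acts on periods by $(u,v)\mapsto(\pm u,v+lu)$ with $l\in\Z$, so its orbits are closed and discrete. Hence the sequence $[\eta_n]$ is eventually constant, and its value is zero.
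\end{proof}

Our construction needs two independent charges. On a torus the charges sum to zero, for suitable orientations, so three pieces are required. This is the reason for the bound $k\geq14$.

\begin{question}
Is the Hamiltonian orbit of every Lagrangian $\#^6\RP$ or $\#^{10}\RP$ in $\R^4$ closed in the $C^1$ topology?
\end{question}

In higher dimensions, and for the tori of \cite{Sch}, one can also find infinitely many Hamiltonian images that are pairwise disjoint. Our method does not give this. The surfaces $K_s$ all meet $K$, because $\chi(K)\neq0$ forces $\beta$ to vanish somewhere.

\begin{question}
Can a ball in $\R^4$ contain infinitely many pairwise disjoint Hamiltonian images of one closed Lagrangian surface?
\end{question}

\begin{thebibliography}{ACLS}

\bibitem[ACLS]{ACLS} M.~S. Atallah, J.-P. Chass\'e, R.~Leclercq and E.~Shelukhin, \textit{Weinstein exactness of nearby Lagrangians and the Lagrangian $C^0$ flux conjecture}, preprint, 2024.

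\bibitem[Aud]{Aud} M.~Audin, \textit{Quelques remarques sur les surfaces lagrangiennes de Givental}, J. Geom. Phys. \textbf{7} (1990), 583--598.

\bibitem[Bir]{Bir} J.~S. Birman, \textit{Mapping class groups and their relationship to braid groups}, Comm. Pure Appl. Math. \textbf{22} (1969), 213--238.

\bibitem[BS]{BS} J.~Brendel and J.~Schmitz, \textit{Lagrangian split tori in $S^2\times S^2$ and billiards}, preprint, 2025.

\bibitem[Che]{Che} Yu.~V. Chekanov, \textit{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. \textbf{223} (1996), 547--559.

\bibitem[Eva]{Eva} J.~D. Evans, \textit{A Lagrangian Klein bottle you can't squeeze}, arXiv:2009.01546.

\bibitem[Giv]{Giv} A.~B. Givental, \textit{Lagrangian imbeddings of surfaces and unfolded Whitney umbrella}, Funct. Anal. Appl. \textbf{20} (1986), 197--203.

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \textit{Introduction to symplectic topology}, third edition, Oxford University Press, 2017.

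\bibitem[Nem]{Nem} S.~Nemirovski, \textit{Homology class of a Lagrangian Klein bottle}, Izv. Math. \textbf{73} (2009), 689--698.

\bibitem[Ono1]{Ono1} K.~Ono, \textit{Floer--Novikov cohomology and the flux conjecture}, Geom. Funct. Anal. \textbf{16} (2006), 981--1020.

\bibitem[Ono2]{Ono2} K.~Ono, \textit{A question analogous to the flux conjecture concerning Lagrangian submanifolds}, Proceedings of the G\"okova Geometry-Topology Conference 2007, 1--14.

\bibitem[Pol]{Pol} L.~Polterovich, \textit{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. \textbf{1} (1991), 198--210.

\bibitem[Sch]{Sch} J.~Schmitz, \textit{A counterexample to Lagrangian Poincar\'e recurrence in dimension four}, preprint, 2024.

\bibitem[She]{She} V.~V. Shevchishin, \textit{Lagrangian embeddings of the Klein bottle and combinatorial properties of mapping class groups}, Izv. Math. \textbf{73} (2009), 797--859.

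\bibitem[Vit]{Vit} C.~Viterbo, \textit{A new obstruction to embedding Lagrangian tori}, Invent. Math. \textbf{100} (1990), 301--320.

\end{thebibliography}

\end{document}
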